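\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qtn}[thm]{Question}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Fr}[1]{\mathfrak{#1}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}

\title[Geodesic submanifolds in variable curvature]{Finiteness of Maximal Geodesic Submanifolds in Variable Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth negatively curved $n$-manifold with infinitely many maximal totally geodesic submanifolds of dimension $m\ge2$ is an arithmetic locally symmetric space, provided that $m>n/2$ or $m>2\log_2(n-m)+3$. The metric need not be analytic and its pinching is arbitrary. In these dimensions, the finiteness theorem for hyperbolic hybrids therefore holds for every negatively curved metric. Some restriction on $m$ is necessary: we give counterexamples for $m=2$ and $m=4$.
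\end{abstract}

\maketitle

\section{Introduction}

\noindent In this paper a \emph{negatively curved manifold} is a connected, complete, smooth Riemannian manifold of finite volume whose sectional curvatures lie between two negative constants, and for which each covariant derivative of the curvature tensor is bounded. Every closed manifold of negative curvature qualifies. A \emph{geodesic submanifold} of an $n$-manifold is a connected, complete, immersed, totally geodesic submanifold of finite volume and dimension between $2$ and $n-1$, considered up to coverings. It is \emph{maximal} if it lies in no geodesic submanifold of larger dimension. We study the following question.

\begin{qtn}\label{qtn:Main}
Can a negatively curved manifold have infinitely many maximal geodesic submanifolds without being an arithmetic locally symmetric space?
\end{qtn}

\noindent We will show that this cannot happen outside the lowest $O(\log n)$ dimensions, and that it does happen for submanifolds of dimensions $2$ and $4$. First we recall what is known.

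\medskip

Fisher, Lafont, Miller and Stover \cite{FLMS} proved finiteness for hyperbolic manifolds with two adjacent dissimilar arithmetic building blocks, such as the hybrids of Gromov and Piatetski-Shapiro \cite{GPS}. Bader, Fisher, Miller and Stover \cite{BFMS1,BFMS2} then proved that a finite-volume real or complex hyperbolic manifold with infinitely many maximal geodesic submanifolds is arithmetic. See also Margulis--Mohammadi \cite{MM} and Baldi--Ullmo \cite{BU}, and see \cite{LM,OS} for bounds on the number of hypersurfaces in a hybrid. Lattices in the remaining rank one groups are arithmetic \cite{Corlette,GS}, so Question \ref{qtn:Main} is settled for locally symmetric metrics.

In variable curvature, Zeghib \cite{ZeghibLam} treated embedded hypersurfaces. The closest result to ours is due to Filip, Fisher and Lowe \cite{FFL}: a closed \emph{real-analytic} manifold of negative curvature with infinitely many geodesic \emph{hypersurfaces} has constant curvature. They ask whether analyticity can be weakened to smoothness, and they propose the study of general codimension. For the manifolds of \cite{FLMS}, our result reads as follows.

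\begin{thm}\label{thm:Simple}
Let $M$ be a non-arithmetic finite-volume hyperbolic $n$-manifold, $n\ge3$, for instance a hybrid. Every negatively curved metric on $M$ has only finitely many maximal geodesic submanifolds of dimension greater than $\min\{n/2,\ 2\log_2n+3\}$.
\end{thm}

Call an integer $m$ with $2\le m<n$ \emph{admissible} if
\[
m>n/2\qquad\text{or}\qquad m>2\log_2(n-m)+3 .
\]
The general statement makes no assumption on the topology of $M$.

\begin{thm}\label{thm:Main}
Let $M$ be a negatively curved $n$-manifold and let $m$ be admissible. If $M$ has infinitely many maximal geodesic submanifolds of dimension $m$, then $M$ is locally symmetric and arithmetic.
\end{thm}

This follows from an analogue of Ratner's measure classification. The terminology is explained in \S\ref{sec:Background}.

\begin{thm}\label{thm:Measure}
Let $M$ be negatively curved, let $m$ be admissible, and let $\mu$ be an ergodic invariant measure on the space of totally geodesic $m$-planes of $M$. Then either $\mu$ is the normalized volume of a geodesic submanifold, or $\mu$-almost every plane is tangent to a single locally symmetric $Z$, which is a geodesic submanifold or $M$ itself.
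\end{thm}

One would like to remove the restriction on $m$ from Theorem \ref{thm:Main}. That is impossible.

\begin{thm}\label{thm:Example}
For $m=2$ and for $m=4$ there is a closed negatively curved manifold that is not locally symmetric and has infinitely many maximal geodesic submanifolds of dimension $m$. These submanifolds are embedded and pairwise disjoint.
\end{thm}

\noindent The proof of Theorem \ref{thm:Measure} has three steps.

\medskip

The first, `Jacobi Rigidity' (\S\ref{sec:Jacobi}), concerns the linearized problem. If a typical plane can be deformed to first order, then the plane and its deformations look as they do in a symmetric space. The only alternative produces a linear space of nonsingular matrices, and admissibility is used only to exclude this.

The second, `Jet Rigidity' (\S\ref{sec:Jet}), replaces analyticity. On a smooth manifold of least dimension containing the support of $\mu$, an identity that holds on the support holds to infinite order. We deduce that, to infinite order, the support lies in a homogeneous space.

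The third (\S\ref{sec:Dynamics}) is Ratner's polynomial drift \cite{Ratner}, arranged as in Einsiedler's exposition \cite{Einsiedler}. There is no group acting on the ambient space, but errors that vanish to infinite order survive any exponential expansion.

Some other ideas are borrowed as well. Splitting an invariant space of Jacobi fields by recurrence is a basic device in Zeghib's work \cite{ZeghibSub}. Lemma \ref{lem:Symmetry} adapts the method of Gromov's open-dense theorem \cite{Gromov} and Nomizu's extension argument \cite{Nomizu}; see \cite{BFL,ZeghibAut} for earlier applications to Anosov flows.

\medskip

\noindent We do not settle the remaining small dimensions. The examples in \S\ref{sec:Examples} come from Hopf fibrations, which suggests the following.

\begin{qtn}
Does Theorem \ref{thm:Main} hold for every $m\notin\{2,4,8\}$? Does Theorem \ref{thm:Simple} hold in all dimensions $m\ge2$?
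\end{qtn}

\section{Background on geodesic planes and Jacobi fields}\label{sec:Background}

Until \S\ref{sec:Examples}, $M$ is a negatively curved $n$-manifold with curvature at most $-a^2<0$ and universal cover $\widetilde M$. We write $G^mM$ for the bundle of tangent $m$-planes and $\ga_v$ for the geodesic with initial vector $v$.

\subsection{Invariant measures}

A \emph{leaf} is a complete totally geodesic $m$-dimensional submanifold $P\subset\widetilde M$. The tangent planes of leaves project to a closed set $\Lambda\subset G^mM$, which is laminated by the images of the leaves. The geodesic flows of the leaves define a flow on
\[
T^1\Lambda=\{(\Pi,v) : \Pi\in\Lambda,\ v\in\Pi,\ |v|=1\}.
\]
A probability measure $\mu$ on $\Lambda$ is \emph{invariant} if it is locally the product of leafwise volume and a transverse measure. Equivalently, its uniform lift $\bar\mu$ to $T^1\Lambda$ is flow-invariant. It is \emph{ergodic} if every measurable union of leaves has measure $0$ or $1$. Every invariant measure is an average of ergodic ones. A leaf of positive measure covers a submanifold of finite volume.

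Objects attached to leaves are always assumed to be measurable and $\pi_1(M)$-equivariant. A property of $\bar\mu$-almost every vector holds at almost every vector of almost every leaf. By \emph{recurrence} we mean Poincar\'e's theorem in the following form. Given a finite flow-invariant measure and a measurable map $\Psi$ to a separable metric space, along almost every orbit $\Psi$ returns arbitrarily close to its initial value, at arbitrarily large positive and negative times.

\subsection{Jacobi fields}

We write the Jacobi equation as $\zeta''=R(\ga',\zeta)\ga'$ and measure $\zeta$ at time $t$ by $|\zeta(t)|+|\zeta'(t)|$. The Jacobi fields orthogonal to $\ga$ form the direct sum of the stable and unstable spaces $E^s$ and $E^u$. These are uniformly transverse, and are respectively contracted and expanded at an exponential rate. Moreover $\langle\zeta',\zeta\rangle$ is negative definite on $E^s$ and positive definite on $E^u$. A subspace of $E^s\oplus\R\ga'\oplus E^u$ \emph{splits} if it is the sum of its intersections with the three summands. For subspaces of fixed dimension this is a closed condition.

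\begin{lemma}\label{lem:Split}
Let $\mu$ be invariant. A measurable flow-invariant field of subspaces $\mathcal V\subset E^s\oplus\R\ga'\oplus E^u$ over $T^1\Lambda$ splits almost everywhere.
\end{lemma}

\begin{proof}
The graded space of $\mathcal V$ for the filtration $E^s\subset E^s\oplus\R\ga'$ is a split subspace. Its distance from $\mathcal V$, measured at time $t$, tends to $0$ as $t\to\infty$. So the distance from $\mathcal V$ to the set of split subspaces tends to $0$ along every orbit, and it vanishes almost everywhere by recurrence.
\end{proof}

\subsection{Subgroups in rank one}\label{ssec:Subgroups}

We will use a standard consequence of the Karpelevich--Mostow theorem (see \cite{Mostow,CG}). Let a connected Lie group of isometries of a negatively curved symmetric space fix no point of the space or of its boundary. Then it preserves a totally geodesic subspace and contains the transvections along all geodesics of that subspace. The subspace contains the axis of every hyperbolic element of the group.

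\section{Jacobi rigidity}\label{sec:Jacobi}

In this section and the next, $m$ is admissible and $\mu$ is an ergodic invariant measure. An \emph{infinitesimal deformation} of a leaf $P$ is a smooth normal field $u$ whose restriction to every geodesic of $P$ is a Jacobi field. By polarization and the Bianchi identity, this means that
\begin{equation}\label{eq:Def}
\nabla^2_{X,Y}u=R(X,u)Y\qquad(X,Y\in TP).
\end{equation}
In particular $u$ is determined by its $1$-jet at any point.

A \emph{family} attaches to almost every leaf a vector space $J$ of infinitesimal deformations. For a geodesic $\ga\subset P$, let $J|_\ga$ and $J^0(\ga)$ be the image and the kernel of restriction to $\ga$. Call $x\in P$ \emph{typical} if $J|_\ga$ splits for almost every $\ga$ through $x$. By Lemma \ref{lem:Split}, almost every point is typical.

Call $\ga$ \emph{regular} if $\dim J^0(\ga)$ is minimal among geodesics of $P$. For $v\in T^1_xP$, the space $J^0(\ga_v)$ is the kernel of $u\mapsto(u(x),\nabla_vu)$. Hence the regular geodesics form an open set on which $J^0$ is smooth, and the irregular directions at $x$ form an algebraic set. If one direction at a point is regular, then almost all are. Applying this twice shows that almost every geodesic of $P$ is regular.

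\medskip

\noindent The main result of the section needs four lemmas. The first is the only place where admissibility enters.

\begin{lemma}\label{lem:Vanish}
If $J\ne0$ and $x$ is typical, then $J^0(\ga)\neq0$ for some $\ga$ through $x$.
\end{lemma}

\begin{proof}
Suppose not. Then $J\cong J|_{\ga_v}$ for every $v\in T^1_xP$, and this space splits for every $v$ by continuity. The quadratic form $q_v(u)=\langle\nabla_vu,u(x)\rangle$ is negative on the stable part and positive on the unstable part, so it is nondegenerate. It depends linearly on $v$. Since $q_{-v}=-q_v$ and the sphere is connected, its signature is $(d,d)$ for some $d\le n-m$.

By Adams--Lax--Phillips \cite{ALP}, a linear space of real symmetric matrices of size $2d$ whose nonzero elements are invertible has dimension at most $\rho(d)+1$. Here $\rho(d)\le2\log_2d+2$ is the Radon--Hurwitz number. Thus $m\le2\log_2(n-m)+3$, and admissibility forces $n-m<m$.

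Now every linear map from $T_xP$ to the normal space has a kernel. So any $u\in J$ with $u(x)=0$ vanishes on a geodesic through $x$, and is zero. Hence $\dim J\le n-m<m$. But for $u\ne0$ the linear map $v\mapsto q_v(u,\cdot)$ embeds $T_xP$ in $J^*$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:Symmetric}
If there is a nonzero family, then almost every leaf is a symmetric space.
\end{lemma}

\begin{proof}
For $u,w\in J$, consider the $1$-form
\[
\omega_{u,w}(X)=\langle\nabla_Xu,w\rangle-\langle u,\nabla_Xw\rangle
\]
on $P$. The Wronskian $\omega_{u,w}(\ga')$ is constant along every geodesic, so $\omega_{u,w}$ is dual to a Killing field. Let $\Fr w$ be the span of these Killing fields.

We claim that $\Fr w\ne0$. At a typical point $x$, Lemma \ref{lem:Vanish} gives $u\ne0$ with $u(x)=0$. For almost every $\ga$ through $x$, the field $u|_\ga$ is nonzero and equals $\zeta^s+\zeta^u$ with both summands in $J|_\ga$. Since $\zeta^s=-\zeta^u$ at $x$, their Wronskian is $\langle(\zeta^u)',\zeta^u\rangle-\langle(\zeta^s)',\zeta^s\rangle>0$. This proves the claim.

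Killing fields restrict to elements of $E^s\oplus\R\ga'\oplus E^u$, so Lemma \ref{lem:Split} applies to $\Fr w$. At almost every $x$, almost every $v\in T^1_xP$ fails to be orthogonal to $\Fr w$, and therefore $\ga_v'\in\Fr w|_{\ga_v}$. So almost every geodesic through $x$ is translated by a one-parameter group of isometries. In particular $P$ is homogeneous.

By Heintze \cite{Heintze}, a homogeneous manifold of negative curvature has a transitive solvable group of isometries that fixes a boundary point $\xi$ and is transitive on the rest of the boundary. A translation along a geodesic not ending at $\xi$ moves $\xi$. So the isometry group is transitive on $P\times\partial P\cong T^1P$. Thus $P$ is two-point homogeneous, and hence symmetric.
\end{proof}

From now on $J\neq0$. By ergodicity almost all leaves are isometric. Let $\Fr h$ be the Lie algebra of Killing fields of $P$, let $\mathcal G$ be its manifold of oriented geodesics, and let $\tau_\ga\in\Fr h$ generate the transvections along $\ga$. The Lie algebra $\Fr h\oplus\Fr{gl}(J)$ acts by vector fields on $\mathcal G\times\Sym^2J$.

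\begin{lemma}\label{lem:Symmetry}
Attach to almost every leaf a nonempty submanifold $\mathcal Y\subset\mathcal G$ and a smooth map $\Phi:\mathcal Y\to\Sym^2J$. Suppose that the unit vectors tangent to geodesics in $\mathcal Y$ carry a finite flow-invariant measure, which is the product of the transverse measure of $\mu$ and a positive leafwise density. Then almost every leaf has a nonempty connected open set $\mathcal Y_0\subset\mathcal Y$ and a subalgebra $\Fr b\subset\Fr h\oplus\Fr{gl}(J)$, tangent to the graph of $\Phi|_{\mathcal Y_0}$, whose projection to $\Fr h$ contains $\tau_\ga$ for every $\ga\in\mathcal Y_0$.
\end{lemma}

\begin{proof}
Let $\Fr b_j(\ga)$ consist of the elements tangent to the graph to order $j$ at $\ga$. For each unit vector choose, measurably, a basis of $J$ and an isometry from its leaf to a fixed model taking the vector to a fixed $v_0$. The $j$-jet of the graph becomes a point $\Psi$ of a real algebraic variety. The group $B=\mathrm{Stab}(\ga_{v_0})\times\GL(J)$ acts algebraically on this variety, and flowing for time $t$ changes $\Psi$ by an element of $B$ that translates $\ga_{v_0}$ by $-t$.

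Orbits of $B$ are locally closed. So recurrence implies that the stabilizer of $\Psi$ contains elements of arbitrarily large translation length. This stabilizer is real algebraic, so it has finitely many components and its Lie algebra is closed under real Jordan decomposition. Hence $\tau_\ga$ lies in the projection of $\Fr b_j(\ga)$, for all $j$ and almost all $\ga\in\mathcal Y$.

The spaces $\Fr b_j(\ga)$ decrease with $j$, and their dimensions are upper semicontinuous in $\ga$. So for some $j$ there is a connected open set $\mathcal Y_0$ on which $\Fr b_j=\Fr b_{j+1}$ has constant dimension. The derivative of a smooth section of $\Fr b_{j+1}$ lies in $\Fr b_j$. Therefore $\Fr b=\Fr b_j(\ga)$ is independent of $\ga\in\mathcal Y_0$, and it is the algebra of all elements tangent to the graph over $\mathcal Y_0$. Its projection contains $\tau_\ga$ for almost every $\ga\in\mathcal Y_0$, hence for all.
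\end{proof}

\begin{lemma}\label{lem:Kernel}
In almost every leaf, $J^0(\ga)\ne0$ for every geodesic $\ga$.
\end{lemma}

\begin{proof}
If all directions at some point are regular, the same holds at a nearby typical point, and Lemma \ref{lem:Vanish} finishes the proof. So assume that in almost every leaf the set $I\subset T^1P$ of irregular vectors projects onto $P$. We derive a contradiction.

Locally $I$ is the pullback of an algebraic subset of $\R^N\times S^{m-1}$ under the smooth map $P\to\R^N$ that records the $1$-jets of a basis of $J$. Stratify $\R^N$ so that over each point of a stratum this algebraic set is either empty, or somewhere a manifold submersing onto the stratum. The preimage of some stratum has interior in $P$. Hence there is a point near which $I$ is a submanifold submersing onto $P$, say of dimension $m+d$. By ergodicity we may take the same $d$ in almost every leaf. Let $I'$ be the union of the flow lines through all such points. It is a submanifold, open in $I$.

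Define a measure $\lambda$ on $I'$ by integrating the $d$-dimensional volume of the fibers $I'_x$ against $\mu$. By Sard's theorem, almost every $I'_x$ is a $d$-manifold that is open in an algebraic set of bounded degree. Its volume is therefore bounded by Crofton's formula, and $\lambda$ is finite.

The tangent space to $I'$ along a flow line, modulo the flow direction, has a basis of Jacobi fields $\zeta_1,\dots,\zeta_{m-1+d}$ of $P$. The density of $\lambda$ on this basis at time $t$ is the norm $D(t)$ of the component of $\bigwedge_i(\zeta_i(t),\zeta_i'(t))$ with $m-1$ horizontal and $d$ vertical factors. As $P$ is symmetric, $D(t)^2$ is a finite linear combination of real exponentials. We have $\int D(t)/D(0)\,d\lambda\le\lambda(I')$ for all $t$. By Fatou's lemma, $D$ tends to infinity in neither direction, so it is constant. Thus $\lambda$ is flow-invariant.

Apply Lemma \ref{lem:Symmetry} to the set $\mathcal Y$ of geodesics in $I'$, with $\Phi=0$. The geodesics in $\mathcal Y_0$ sweep out an open subset of $P$. They have no common endpoint, since otherwise $D$ would be the area element of a family of concentric horospheres, which is not constant. By \S\ref{ssec:Subgroups} their transvections generate $\Fr h$. So $\Fr h$ is tangent to $\mathcal Y_0$, which is then open in $\mathcal G$. This is impossible, because almost every geodesic is regular.
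\end{proof}

\begin{thm}[Jacobi Rigidity]\label{thm:Jacobi}
Let $J$ be a nonzero family. Then almost every leaf $P$ is symmetric, and the values of $J$ form a parallel subbundle $\nu_J$ of its normal bundle. Along every geodesic $\ga\subset P$, the operator $R(\ga',\cdot)\ga'$ preserves $\nu_J$ and is parallel on it, and $J|_\ga$ consists of all Jacobi fields with values in $\nu_J$.
\end{thm}

\begin{proof}
We first make $\Fr h$ act on $J$. If $u\in J^0(\ga)$, then $\nabla u$ is parallel along $\ga$ by \eqref{eq:Def}, so $|\nabla u|$ defines a Euclidean norm on $J^0(\ga)$. For regular $\ga$, let $\Phi(\ga)\in\Sym^2J$ be the sum of the squares of an orthonormal basis of $J^0(\ga)$. Apply Lemma \ref{lem:Symmetry} to the regular geodesics, with the measure $\bar\mu$. Since $\mathcal Y_0$ is open in $\mathcal G$, the algebra $\Fr b$ maps onto $\Fr h$, and this map splits by Levi's theorem. We obtain a representation on $J$ of the simply connected group $\widetilde H$ with Lie algebra $\Fr h$.

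Fix $\ga_0\in\mathcal Y_0$. Call $h\in\widetilde H$ \emph{good} if it maps $J^0(\ga_0)$ isometrically into $J^0(h\ga_0)$. All $h$ near the identity are good. In particular $\tau_{\ga_0}$ is skew on $J^0(\ga_0)$. Being diagonalizable over $\R$, it vanishes there. So the good set is invariant under right multiplication by $\exp(\R\tau_{\ga_0})$. Its interior is also right invariant under the stabilizer of $\ga_0(0)$, which is connected. Indeed, for $k$ in this stabilizer, goodness of $hk$ involves only $1$-jets at the point $h\ga_0(0)$, and is given by equations analytic in $k$. These two subgroups generate $\widetilde H$, so every $h$ is good.

Let $V$ be the submodule generated by $J^0(\ga_0)$. It is the span of the $J^0(\ga)$ over all regular $\ga$, so it does not depend on our choices. Let $V_0(\ga)$ be the kernel of $\tau_\ga$ on $V$. We claim that
\begin{equation}\label{eq:Zero}
V_0(\ga)\subset J^0(\ga)\quad\text{for every }\ga .
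\end{equation}
The integral of $\Phi$ over the unit vectors based within distance $1$ of $x$ is a positive definite element of $\Sym^2V$, so it defines a norm $\|\cdot\|_x$ on $V$. These norms are canonical and $\widetilde H$-equivariant. Thus an element $u\in V_0(\ga)$ has constant norm along $\ga$. For almost every $\ga$, recurrence shows that $\|\cdot\|_{\ga(t)}$ is boundedly equivalent to the norm of the $1$-jet along sequences $t\to\pm\infty$. Then $u|_\ga$ has neither a stable nor an unstable part, so it is zero. Hence $V_0(\ga)=J^0(\ga)$ for some regular $\ga$, and \eqref{eq:Zero} follows because every $h$ is good.

\medskip

Now let $\ga$ be any geodesic. The eigenvalues of $\ad\tau_\ga$ are integer multiples of the least positive one, $\kappa$. Since $V$ is generated by vectors of weight zero, its weights lie in $\kappa\mathbb Z$. Choose a copy of $\Fr{sl}_2(\R)$ in $\Fr h$ belonging to the root $\kappa$, which contains $\tau_\ga$ and a rotation about $\ga(0)$. Under this subalgebra, $V$ is a sum of spaces of binary forms of even degree.

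Consider a summand of degree $2k$ in variables $\alpha,\beta$. Its zero weight vector is $(\alpha\beta)^k$. The rotates of this vector span the forms of degree $k$ in $\alpha\beta$ and $\alpha^2-\beta^2$. This space has dimension $k+1$, so it is a full eigenspace of the half-turn $(\alpha,\beta)\mapsto(\beta,-\alpha)$. Hence the summand has a basis of vectors $u_j$ of weight $j\kappa$, $|j|\le k$, such that each $u_j-u_{-j}$ is a combination of rotates of $u_0$. Translating along $\ga$ and using \eqref{eq:Zero}, we find that
\[
e^{j\kappa t}u_j(\ga(t))=e^{-j\kappa t}u_{-j}(\ga(t)).
\]
Call this vector $w(t)$, where $j\ge1$. Both $e^{j\kappa t}w$ and $e^{-j\kappa t}w$ are Jacobi fields, which forces $w'=0$ and $R(\ga',w)\ga'=j^2\kappa^2w$. So $V|_\ga$ is spanned by pairs $e^{\pm j\kappa t}w$ with $w$ a parallel eigenfield. All the assertions of the theorem follow for $V$.

It remains to see that $J=V$. Orthogonal projection to $\nu_V^\perp$ preserves Jacobi fields, so it maps $J$ onto a family $J'$. Let $\ga$ be regular for $J$. If the projection of $u\in J$ vanishes on $\ga$, then $u|_\ga\in V|_\ga$, so $u\in V+J^0(\ga)=V$. Thus no nonzero element of $J'$ vanishes on $\ga$, and $J'=0$ by Lemma \ref{lem:Kernel}. The same implication now applies to every $u\in J$.
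\end{proof}

\section{Jet rigidity}\label{sec:Jet}

We now apply Theorem \ref{thm:Jacobi} to the support $S\subset G^mM$ of $\mu$, which is a union of leaves. For $\Pi\in S$, let $T_\Pi\subset T_\Pi G^mM$ be the common kernel of the differentials of all smooth functions that vanish on $S$. It contains the directions along the leaf. Modulo these, $T_\Pi G^mM$ is $\Pi^\perp\oplus\mathrm{Hom}(\Pi,\Pi^\perp)$, the space of $1$-jets of normal fields.

\begin{lemma}\label{lem:Tangent}
There is a family $J$, defined on every leaf in $S$, whose $1$-jets at $\Pi$ form the image of $T_\Pi$.
\end{lemma}

\begin{proof}
Work in $\widetilde M$, and let $P=\exp\Pi$. For $\Pi'$ near $\Pi$, write $\exp\Pi'$ over a large ball in $P$ as the graph of a normal field $U(\Pi')$. For $\xi\in T_\Pi$ set $u=dU(\xi)$. Its $1$-jet is the image of $\xi$.

Given $y,y'\in P$, join the two points of the graph above them by a geodesic. The normal displacement of this geodesic from the graph is a smooth function of $\Pi'$ that vanishes on $S$. So its derivative along $\xi$ vanishes, which says that $u$ is a Jacobi field on $[y,y']$.

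The map sending $\Pi'$ to the tangent plane of the graph above $y$ is smooth, takes $S$ into $S$, and does not change $U$ on $S$. Hence the space of fields $u$ is the same for all base points in $P$.
\end{proof}

Let $\X=G/K$ be a negatively curved symmetric space, with $G$ its full isometry group and $\Fr g=\Fr k\oplus\Fr p$. Let $F$ be the bundle of linear isometric embeddings $x:\Fr p\to T_pM$, which we call \emph{frames}. Each $r\in\Fr g$ defines a complete vector field $Y_r$ on $F$, depending linearly on $r$. For $r\in\Fr p$ it generates parallel transport along the geodesic with velocity $x(r)$, and for $r\in\Fr k$ it generates the right action of $K$. We write $x*r$ for the time-one image of $x$ under $Y_r$. On the frames $G$ of $\X$ itself, these are the left invariant fields.

\begin{thm}[Jet Rigidity]\label{thm:Jet}
Suppose that no leaf has positive measure. Then there are a space $\X$ as above, a Lie triple system $\Fr p_0\subset\Fr p$, and planes $E_\Pi\supset\Pi$ defined for almost every $\Pi$, with the following properties. Call a frame $x$ \emph{adapted} to $\Pi$ if $x(\Fr p)=E_\Pi$, $x(\Fr p_0)=\Pi$, and $x$ intertwines the curvature tensors of $\X$ and $M$.
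\begin{enumerate}
\item Adapted frames exist and are preserved by parallel transport along leaves.
\item At every $x$ in the closure of the adapted frames, $[Y_r,Y_s]=Y_{[r,s]}$. Moreover, for each $N$ and uniformly in $x$ and in $|r|,|s|\le1$,
\begin{equation}\label{eq:Conj}
\frac{d}{dt}\Big|_{t=0}(x*ts)*(e^{-t\ad s}r)=Y_s(x*r)+O(|r|^N).
\end{equation}
\item Fix an adapted frame $x$ and an integer $N$. Every adapted frame at small distance $\delta$ from $x$ is within $O(\delta^N)$ of $x*r$ for some $r=O(\delta)$.
\end{enumerate}
\end{thm}

\begin{proof}
The dimension of $T_\Pi$ is upper semicontinuous and constant on leaves. So it is minimal on an open subset of $S$, which has full measure by ergodicity. Let $\Pi_0$ lie in this subset. Choose functions vanishing on $S$ whose differentials at $\Pi_0$ form a basis of the annihilator of $T_{\Pi_0}$. Near $\Pi_0$ their zero set is a submanifold $\calM$ that contains $S$, and $T_\Pi\calM=T_\Pi$ for all $\Pi\in S\cap\calM$. If a smooth function on $\calM$ vanishes on $S$, then so does its differential. By induction:
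\begin{equation}\label{eq:Flat}
\text{a smooth function on $\calM$ that vanishes on $S$ has zero Taylor series at $\Pi_0$.}
\end{equation}
The same holds on the sphere bundle $\calM^1=\{(\Pi,v)\}$ over $\calM$, for functions that vanish above $S$.

Let $J$ be the family from Lemma \ref{lem:Tangent}. If $J=0$, then $\calM$ is a piece of a leaf and has positive measure. So $J\ne0$ and Theorem \ref{thm:Jacobi} applies. Let $\pi:\calM\to M$ be the projection, and put
\[
E_\Pi=d\pi(T_\Pi)=\Pi\oplus\nu_J .
\]
Its dimension $k$ is constant almost everywhere. Take $\Pi_0$ in the corresponding set of full measure, and let $p=\pi(\Pi_0)$.

By \eqref{eq:Flat}, the minors of $d\pi$ of size $k+1$ have zero Taylor series. The constant rank theorem for power series gives a $k$-dimensional submanifold $Z$ through $p$ such that $\pi$ maps $\calM$ into $Z$ to infinite order at $\Pi_0$. (One can take the image of a transversal to $\ker d\pi$.) Extend $E$ to a smooth bundle over $\calM$. The inclusions $d\pi(T\calM)\subset E$ and $\Pi\subset E_\Pi$ hold on $S$. So, again to infinite order, $E=TZ$ and the map $(\Pi,v)\mapsto v$ sends $\calM^1$ into $T^1Z$.

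At a point $(\Pi_0,v_0)$, the image of the differential of this map consists of the Jacobi fields coming from $T^1P$ together with $J|_{\ga_{v_0}}$. By Theorem \ref{thm:Jacobi} it has dimension $2k-1$. The map is therefore a submersion to $T^1Z$ at the level of Taylor series, and identities of Taylor series on $\calM^1$ descend to $T^1Z$.

We apply this twice. Above $S$, the generator of the geodesic flow is tangent to $\calM^1$. Hence the second fundamental form $\mathrm{II}(v,v)$ of $Z$ vanishes to infinite order at $v_0$. Above $S$ we also have $(\nabla_vR)(v,w)v=0$ for $w\in E$, by Theorem \ref{thm:Jacobi}. Hence this holds for $v,w\in TZ$ to infinite order at $v_0$. Both expressions are polynomial in $v$, and the second determines $\nabla R$ on $TZ$ by the usual polarization with the Bianchi identities. Thus $Z$ is totally geodesic and locally symmetric to infinite order at $p$.

\medskip

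In particular $E_{\Pi_0}$ is invariant under $R$, and $R|_E$ is annihilated by the derivations $R(v,w)$ for $v,w\in E$. So $R|_E$ is the curvature tensor of a symmetric space $\X$, in which $\Pi_0$ is a Lie triple system. The data $(\Pi,E,R|_E)$ are parallel along leaves, so their isometry type is almost everywhere constant. This proves (1).

Let $x$ be adapted to $\Pi_0$. The Taylor series of a metric in normal coordinates is determined by the curvature and its covariant derivatives. Therefore $\exp\circ\,x\circ\exp^{-1}:\X\to M$ is, to infinite order at the origin, a totally geodesic isometry onto $Z$. Differentiating and orthonormalizing gives a map $\iota$ from a neighborhood of $e\in G$ to $F$ that carries each left invariant field $r$ to $Y_r$, to infinite order at $e$. The identities in (2) hold exactly in $G$. So the bracket relation holds at $x$, and the error in \eqref{eq:Conj} has zero Taylor series in $r$. The estimate is uniform because the derivatives of $R$ are bounded, and it passes to the closure.

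Finally, let $x'$ be adapted and at distance $\delta$ from $x$. Then $x'(\Fr p_0)\in S$ is within $O(\delta)$ of $\Pi_0$. So $x'$ is within $O(\delta^N)$ of a frame tangent to $Z$ that intertwines the curvature tensors up to $O(\delta^N)$. Since $K$ is the stabilizer of the curvature tensor in $\mathrm O(\Fr p)$, such a frame is within $O(\delta^N)$ of the image of $\iota$. As $\iota(\exp r)$ and $x*r$ have the same Taylor series, (3) follows.
\end{proof}

\section{Polynomial drift and proofs of the main theorems}\label{sec:Dynamics}

\subsection{Classification of invariant measures}

\begin{proof}[Proof of Theorem \ref{thm:Measure}]
We may assume that no leaf has positive measure, so that Theorem \ref{thm:Jet} applies. Let $H<G$ be the connected simple subgroup with Lie algebra $\Fr h=\Fr p_0+[\Fr p_0,\Fr p_0]$. The fields $Y_s$, $s\in\Fr h$, integrate to a right action of $H$ on the adapted frames. Lift $\mu$ to these frames using Haar measure on the stabilizer of $\Fr p_0$ in $K$. The lift is $H$-invariant. Let $\hat\mu$ be an ergodic component that projects to $\mu$. By Moore's theorem it is ergodic under every nontrivial one-parameter unipotent subgroup of $H$. Set
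\[
\Fr s=\Big\{r\in\Fr g:\int Y_r\phi\,d\hat\mu=0\text{ for all }\phi\in C_c^\infty(F)\Big\}.
\]
This is the set of $r$ whose flow preserves $\hat\mu$. It contains $\Fr h$, and it is a subalgebra by Theorem \ref{thm:Jet}(2).

By \S\ref{ssec:Subgroups}, $\Fr s=\Fr q\oplus(\Fr s\cap\Fr k)$ for a Lie triple system $\Fr q\supset\Fr p_0$. Let $x$ lie in the support of $\hat\mu$. Parallel transport of $x$ along geodesics tangent to $x(\Fr q)$ stays in the support. So the transported plane remains invariant under $R$, with constant curvature components. By Cartan's criterion, $Z_x=\exp x(\Fr q)$ is totally geodesic and locally symmetric. It does not change when $x$ moves under the flows of $\Fr s$. The map $x\mapsto x(\Fr q)$ takes $\hat\mu$ to an invariant measure on planes of dimension $\dim\Fr q$. If some $Z_x$ has positive measure, then it has finite volume, and the theorem follows from ergodicity of $\mu$. We assume that every $Z_x$ has measure zero, and we will find an element of $\Fr s$ in a complement of $\Fr s$.

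\medskip

\noindent\emph{Step 1: Choosing nearby generic frames.} Write $\Fr g=\Fr s\oplus\Fr c\oplus\Fr r$ as $H$-modules, where $\Fr c$ is trivial and $\Fr r$ has no nonzero fixed vectors. The centralizer of $H$ fixes the base point of $\X$, so $\Fr c\subset\Fr k$. Thus $\exp\Fr c$ preserves adapted frames and commutes with $H$.

Fix finitely many one-parameter unipotent subgroups that generate $H$. Choose a set $Q$ of adapted frames with $\hat\mu(Q)>0.99$ on which the Birkhoff averages of each $\phi\in C_c(F)$ along these subgroups converge uniformly. Let $B$ be a small ball about $0$ in $\Fr s$. Let $Q'$ be the set of $x$ such that $x*s\in Q$ for at least nine tenths of all $s\in B$. Then $\hat\mu(Q')\ge0.9$, so there are $x_j\to x$, all in $Q'$, with $Z_{x_j}\ne Z_x$.

For $y\in x*B$, choose a small submanifold $\mathcal N_y$, varying smoothly with $y$, that contains $y*r$ for all small $r\in\Fr r$ and is complementary to $Y_{\Fr s\oplus\Fr c}(y)$. The implicit function theorem gives maps $f_j:B\to\Fr s$ and $c_j:B\to\Fr c$ with
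\[
(x_j*f_j(s))*c_j(s)\in\mathcal N_{x*s},
\]
where $f_j\to\mathrm{id}$ in $C^1$ and $c_j\to0$. For large $j$, at least half of all $s\in B$ have both $x*s$ and $x_j*f_j(s)$ in $Q$. Some $s$ works for infinitely many $j$. After renaming, we have $x,x_j\in Q$ with $x_j\to x$ and $x_j\ne x$, and $c_j\to0$ in $\Fr c$ with $y_j=x_j*c_j\in\mathcal N_x$.

If $y_j=x$, then $\exp c_j$ takes one generic point to another, so it preserves $\hat\mu$. The stabilizer of $\hat\mu$ in $K$ is closed, so for large $j$ this gives $c_j\in\Fr s\cap\Fr c=0$ and $x_j=x$. Hence $y_j\ne x$ for large $j$. Let $\delta_j$ be the distance between them and fix a large $N$. By Theorem \ref{thm:Jet}(3) and the choice of $\mathcal N_x$,
\[
d(y_j,x*r_j)=O(\delta_j^N)\quad\text{for some }r_j\in\Fr r\text{ with }|r_j|\asymp\delta_j .
\]
Pass to a subsequence along which $r_j/|r_j|$ converges, and let $\{n_s\}$ be one of our unipotent subgroups that does not fix the limit.

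\medskip

\noindent\emph{Step 2: Following the two orbits.} Fix a small $\eta>0$, and let $T_j$ be the first $s>0$ with $|\Ad(n_s^{-1})r_j|=\eta$. Then $T_j\to\infty$ and $T_j=O(\delta_j^{-1})$. We claim that, uniformly for $0\le s\le T_j$,
\begin{equation}\label{eq:Drift}
d\big(y_jn_s,\ (xn_s)*\Ad(n_s^{-1})r_j\big)\le C\eta^2+o(1)\qquad(j\to\infty),
\end{equation}
with $C$ independent of $\eta$.

Write $n_s=k\exp(tv)k'$, where $k,k'\in H\cap K$, $v\in\Fr p_0$ is a fixed unit vector, and $0\le t=O(\log\delta_j^{-1})$. The identity $(z*r)k=(zk)*\Ad(k^{-1})r$ is exact, so only the middle factor causes errors. For $0\le\sigma\le t$ put $r(\sigma)=e^{-\sigma\ad v}\Ad(k^{-1})r_j$. Decomposing into weight spaces gives
\[
|r(\sigma)|=O\big(\delta_j+\eta e^{-\kappa(t-\sigma)}\big)
\]
for some $\kappa>0$. By \eqref{eq:Conj}, the velocity of the curve $(xk\exp(\sigma v))*r(\sigma)$ differs from $Y_v$ by $O(|r(\sigma)|^N)$. The time-$t$ flow of $Y_v$ is $e^{\beta t}$-Lipschitz for some $\beta$. So the left side of \eqref{eq:Drift} is
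\[
O(\delta_j^Ne^{\beta t})+O\Big(\int_0^te^{\beta(t-\sigma)}|r(\sigma)|^N\,d\sigma\Big).
\]
This proves \eqref{eq:Drift} if $N$ was chosen large enough.

\medskip

\noindent\emph{Step 3: Extra invariance.} Along a subsequence, the polynomials $\theta\mapsto\eta^{-1}\Ad(n_{\theta T_j}^{-1})r_j$ converge on $[0,1]$. The value of the limit at $1$ is a unit vector $r_\eta\in\Fr r$. Let $\phi\in C_c^\infty(F)$ and $\ep>0$. For $(1-\ep)T_j\le s\le T_j$, \eqref{eq:Drift} gives
\[
\phi(y_jn_s)-\phi(xn_s)=\eta\,(Y_{r_\eta}\phi)(xn_s)+O(\eta^2+\ep\eta)+o(1).
\]
Average over this interval. The left side tends to $0$, because $x,x_j\in Q$ and $y_jn_s=(x_jn_s)*c_j$ with $c_j\to0$. Letting $\ep\to0$, we get $\int Y_{r_\eta}\phi\,d\hat\mu=O(\eta)$. Any limit of the $r_\eta$ as $\eta\to0$ is then a unit vector in $\Fr r\cap\Fr s$, which is absurd.
\end{proof}

\subsection{Limits of maximal geodesic submanifolds}

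Recall that, outside a compact set, $M$ is a finite disjoint union of quotients of horoballs \cite{Eberlein}. The same applies to each geodesic submanifold. Consequently a geodesic submanifold is properly immersed and has finitely generated fundamental group. This group determines it, so there are only countably many geodesic submanifolds.

\begin{prop}\label{prop:Limit}
Let $\mu_i$ be the normalized volumes of distinct maximal geodesic submanifolds $N_i$ of dimension $m$. A subsequence converges to an invariant probability measure $\mu$, and $\mu(G^mZ)=0$ for every geodesic submanifold $Z$.
\end{prop}

\begin{proof}
We use the following observation twice. If every orbit segment of length $T$ spends time at most $L$ in a set $A\subset T^1\Lambda$, then $\bar\mu_i(A)\le L/T$.

Let $f$ be the Busemann function measuring depth in a cusp. Along geodesics, $f''\le-a(1-f'^2)$. Let $A$ be the set of vectors with $f>T$ and $|df(v)|\le1/2$. A segment of length $T$ that meets $A$ stays in the cusp, so it spends time at most $4/(3a)$ in $A$. Since $m\ge2$, the set $A$ contains a definite proportion of the unit vectors in each plane of depth greater than $T$. Hence $\mu_i(f>T)=O(1/T)$, and a subsequence converges to an invariant probability measure $\mu$.

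Now let $f$ be the distance to a lift $\widetilde Z$ of $Z$, and let $\mathcal C\subset G^m\widetilde Z$ be compact. Say that $v$ \emph{turns} if $f(\ga_v(1))$ and $f(\ga_v(-1))$ both exceed $f(\ga_v(0))$. As $f$ is convex, the velocity of a geodesic turns for total time at most $2$.

We claim that there is $\theta>0$ such that, in every plane near $\mathcal C$ and not tangent to $\widetilde Z$, a proportion at least $\theta$ of the unit vectors turn. Consider a sequence of such planes converging to some $\Pi\in\mathcal C$. Divide $f(\ga_v(t))$ by the distance from the plane to $G^m\widetilde Z$. Along a subsequence the result converges uniformly, for $|t|\le 1$, to $|\zeta_v(t)|$. Here $\zeta_v$ is the Jacobi field normal to $\widetilde Z$ with initial data $(w,Lv)$, where $L$ is linear and $(w,L)\ne0$. If $w\ne0$ choose $v$ with $Lv\perp w$, and if $w=0$ choose $v$ with $Lv\ne0$. Then $|\zeta_v(\pm1)|>|\zeta_v(0)|$. This persists for nearby $v$, which proves the claim.

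Given $T$, let $O$ be a very small neighborhood of $\mathcal C$, and let $A$ be the image in $T^1\Lambda$ of the turning vectors in planes of $O$. Lift an orbit segment of length $T$ to $\widetilde M$. Each visit to $A$ is due to a translate of $\widetilde Z$ that stays within distance $1$ of the whole segment. In particular this translate passes near the point of the first visit, which lies over a fixed compact subset of $M$. So the number of these translates is bounded independently of $T$, and $\bar\mu_i(A)=O(1/T)$. By maximality, no plane of $N_i$ is tangent to $Z$ unless $N_i=Z$. For all other $i$, the image of $O$ therefore has $\mu_i$-measure at most a constant times $1/(\theta T)$. Letting $i\to\infty$ and then $T\to\infty$ shows that the image of $\mathcal C$ is $\mu$-null.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:Main} and \ref{thm:Simple}]
Let $\mu$ be given by Proposition \ref{prop:Limit}. By countability, some ergodic component of $\mu$ gives measure zero to $G^mZ$ for every geodesic submanifold $Z$. Theorem \ref{thm:Measure} then shows that $M$ is locally symmetric. It is arithmetic by the results of \cite{BFMS1,BFMS2,Corlette,GS} quoted in the introduction. This proves Theorem \ref{thm:Main}.

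By Mostow--Prasad rigidity, a non-arithmetic hyperbolic manifold of dimension at least $3$ carries no arithmetic locally symmetric metric. Theorem \ref{thm:Simple} follows.
\end{proof}

\section{Examples}\label{sec:Examples}

We now prove Theorem \ref{thm:Example}. Two complex lines in the complex hyperbolic plane never share a geodesic, and the same is true over the quaternions. In high codimension this will let us pull all the lines apart while keeping them totally geodesic.

\subsection{The manifold and the foliation}

Let $\K$ be the complex numbers or the quaternions, and let $m=\dim_\R\K$. Let $\mathcal O$ be the $\mathbb Z[\sqrt2]$-span of the standard basis of $\K$. Consider the unitary group over $\mathcal O$ of the form
\[
-\sqrt2\,|z_0|^2+|z_1|^2+\dots+|z_N|^2 .
\]
Its principal congruence subgroup of level $3$ is a torsion-free cocompact lattice. Let $(M,g_0)$ be the corresponding quotient of $\K$-hyperbolic $N$-space, with curvature in $[-4,-1]$.

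The subspace $z_3=\dots=z_N=0$ covers a closed totally geodesic submanifold $Z$, which is embedded because it is a component of the fixed set of an involution. The stabilizer of this subspace acts trivially on the last $N-2$ coordinates, since it acts on them through a finite torsion-free group. So $Z$ does not depend on $N$, and its normal bundle is $\nu=L\otimes\R^{N-2}$ for a fixed bundle $L$ with connection.

Each tangent space of $Z$ is a copy of $\K^2$. The Hopf map
\[
\eta(X_1,X_2)=(|X_1|^2-|X_2|^2,\ 2X_1\bar X_2)
\]
defines a parallel quadratic map $\eta:TZ\to E$ to a Euclidean bundle of rank $m+1$, with $|\eta(X)|=|X|^2$. It identifies the bundle of tangent $\K$-lines with the unit sphere bundle $\Sigma$ of $E$. The totally geodesic $\K$-lines of $Z$ lift to a foliation $\mathcal F$ of $\Sigma$, whose leaves are horizontal for the connection on $E$. Lines defined over $\mathcal O$ give closed leaves, and these are dense in $\Sigma$.

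By Narasimhan--Ramanan \cite{NR}, a Euclidean bundle with metric connection over a compact manifold embeds isometrically in a trivial bundle so that its connection is induced by orthogonal projection. (The real case follows from the unitary one by complexifying.) Apply this to $L^*\otimes E$ and tensor with $L$. Since $E$ is a parallel subbundle of $L\otimes L^*\otimes E$, for large $N$ we obtain an embedding $E\subset\nu$ that induces the given connection on $E$.

Let $\pi:\nu\to Z$ be the projection, $y$ the fiber variable, and $Dy$ its covariant differential. Our choice of embedding gives
\begin{equation}\label{eq:Perp}
D_Vy\perp E\qquad\text{for }V\in T\mathcal F .
\end{equation}
Call a symmetric $2$-tensor on $\nu$ \emph{horizontal} if it vanishes whenever one argument is vertical. The Jacobi equation shows that the pullback of $g_0$ under $y\mapsto\exp(\ep y)$ is $\pi^*g_Z+\ep^2b_\ep$, where $b_\ep$ is smooth in $\ep$ and $b_0-|Dy|^2$ is horizontal.

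\subsection{Making the leaves totally geodesic}

Let $\calT$ be the vector space of symmetric $2$-tensors $b$ on $\nu$ such that every geodesic $\ga$ of every leaf is critical for $\int b(\ga',\ga')$. If a metric belongs to $\calT$, then the leaves are totally geodesic for it. Clearly $\pi^*g_Z\in\calT$.

\begin{lemma}\label{lem:Correct}
There are tensors $e_\ep$, smooth in $\ep$ and supported in $|y|\le2$, such that $b_\ep+e_\ep\in\calT$, each $e_\ep$ vanishes on pairs of vertical vectors, and $e_0$ is horizontal.
\end{lemma}

\begin{proof}
Along $\Sigma$, choose a projection $Q:T\nu\to T\mathcal F$ that kills vertical vectors, and a projection $Q':T\nu\to T\Sigma$ that keeps vertical vectors vertical. Put
\[
e'_\ep(V,W)=b_\ep(QV,QW)-b_\ep(QV,Q'W)-b_\ep(Q'V,QW).
\]
This vanishes on pairs of vertical vectors, and $e'_0$ is horizontal by \eqref{eq:Perp}. Extend it to $\nu$ with the same properties and with support in $|y|\le2$.

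The tensor $b_\ep+e'_\ep$ vanishes on $T\mathcal F\times T\Sigma$, so leaf geodesics are critical for it under variations inside $\Sigma$. Its Euler--Lagrange expression along a leaf geodesic is therefore a covector conormal to $\Sigma$, which depends quadratically on $\ga'$. For a tensor that vanishes along $\Sigma$, the Euler--Lagrange expression is minus its normal derivative evaluated on $(\ga',\ga')$. Since $d\pi$ is injective on $T\mathcal F$, a horizontal tensor $e''_\ep$ of this kind can be chosen to cancel the first expression. Take $e_\ep=e'_\ep+e''_\ep$.
\end{proof}

This correction may create positive curvature, so we need one more element of $\calT$. Let $\psi(y)$ be a smooth convex radial function that equals $|y|^2$ for $|y|\le3$ and is affine in $|y|$ for $|y|\ge4$. Let $\chi\ge0$ be a compactly supported radial function equal to $1$ on the unit ball. For $A\ge4$, define
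\[
k(V,V)=\chi(y/A)\Big((\psi(y)+1)|X|^2-2\langle y,\eta(X)\rangle\Big),\qquad X=d\pi(V).
\]
For $|y|\le3$ and $|X|=1$ this equals $|y-\eta(X)|^2$. So $k$ is nonnegative near $\Sigma$ and vanishes on vectors tangent to leaves. Hence $k\in\calT$.

\subsection{Proof of Theorem \ref{thm:Example}}

Let $\lambda$ be large and $\ep$ small. Define $g$ by adding to $g_0$ the pushforward of $\ep^2(e_\ep+\lambda k)$ under $y\mapsto\exp(\ep y)$. Then $\Sigma$ is embedded in $M$, and all its leaves are totally geodesic for $g$.

We estimate the curvature. In Fermi coordinates $(z,\ep y)$ about $Z$, Lemma \ref{lem:Correct} shows that the components of $g-g_0$ have the form $\ep^2h_{ij}(z,y,\ep)$. Here $h$ is smooth and compactly supported in $y$, and $h_{ij}=0$ when both indices are vertical. So $g-g_0$ is $O(\ep)$ in $C^1$, and so are its second derivatives, except those in two vertical directions. For a unit decomposable bivector $\sigma$, the sectional curvatures therefore satisfy
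\[
K_g(\sigma)=K_{g_0}(\sigma)-\frac12\sum\frac{\partial^2h_{ij}}{\partial y_\alpha\partial y_\beta}\,\sigma^{\alpha i}\sigma^{\beta j}+O(\ep).
\]
Let $\sigma'$ be the part of $\sigma$ with one vertical and one horizontal index. The tensor $e_\ep$ contributes at most $C|\sigma'|$, and only where $|y|\le2$. In the region $|y|\le3$, the tensor $\lambda k$ contributes $-\lambda|\sigma'|^2$. Elsewhere it contributes at most $C\lambda/A$, because $\psi$ is convex and of linear growth. The constant $C$ does not depend on $\lambda$ or $A$. Hence
\[
K_g\le-1+\frac{C^2}{4\lambda}+\frac{C\lambda}{A}+O(\ep).
\]
Choosing $\lambda$ large, then $A$ large, and then $\ep$ small makes $g$ negatively curved. Some planes along $Z$ then have curvature less than $-5$, while $g=g_0$ away from $Z$. So $g$ is not locally symmetric.

\medskip

It remains to arrange maximality. Fix $p\in\Sigma$, and let $\ell_p$ be the tangent plane to its leaf. Choose coordinates $(x_1,\dots,x_m,w)$ on $M$, centered and orthonormal at $p$, such that $w$ is constant on each plaque of $\mathcal F$. Adding to $g$ any tensor that is quadratic in $dw$ leaves the leaf geodesics critical. Add a cutoff of
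\[
x_1^2B_1(dw,dw)+x_2^2B_2(dw,dw),
\]
where $B_1$ and $B_2$ are small symmetric matrices. At $p$ this changes the operator $R(\partial_{x_i},\cdot)\partial_{x_i}$ on $\ell_p^\perp$ by $B_i$, for $i=1,2$. A generic pair of symmetric matrices has no common invariant subspace other than zero and the whole space. So we may assume that the operators $R(v,\cdot)v$, $v\in\ell_p$, act irreducibly on $\ell_p^\perp$. The new metric is still negatively curved and not locally symmetric.

Irreducibility persists at all $p'\in\Sigma$ near $p$. If a totally geodesic submanifold contains the leaf through $p'$, then its tangent space is invariant under these operators, so it equals $\ell_{p'}$ or $T_{p'}M$. Thus every closed leaf passing near $p$ is a maximal geodesic submanifold. There are infinitely many such leaves, because closed leaves are dense. As leaves of a foliation of $\Sigma$, they are embedded and pairwise disjoint. \qed

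\end{document}
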